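\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\F{\mathcal F}
\newcommand\G{\mathcal G}
\newcommand\Par{\mathcal P}
\newcommand\bu{\mathbf u}
\newcommand\bg{\mathbf g}
\newcommand\by{\mathbf y}
\newcommand\bmm{\mathbf m}
\newcommand\bz{\mathbf z}
\newcommand{\kld}[2]{\mathbf d(#1\,\|\,#2)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
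\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Efficient approximation of Sherrington--Kirkpatrick\\ Gibbs measures at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gibbs measure of the Sherrington--Kirkpatrick model on $N$ spins can be sampled in polynomial time at inverse temperature $\beta<1$ and zero field. For $\beta>1$, stable algorithms fail even in normalized Wasserstein distance. Ho and Maillard studied another criterion, the specific relative entropy, for the branching random walk. Does the Sherrington--Kirkpatrick model have a hardness threshold for this criterion?

We show that it has none. For every inverse temperature and every uniform external field, recursive sampling on a renormalized tree of depth at most $K$ produces a law whose expected relative entropy with respect to the Gibbs measure is $O(N/K+K)$. Any fixed specific relative entropy is therefore reached in time linear in the size of the input, and a total relative entropy $O(\sqrt N)$ is reached in polynomial time. This covers the whole spin glass phase. The proof uses Lopatto's recent theorem that the Parisi measure has connected support.

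\paragraph{Keywords:} Sherrington--Kirkpatrick model; Gibbs measure; Kullback--Leibler divergence; Parisi formula.

\paragraph{MSC2020 subject classifications:} 82D30, 60K35, 68Q87, 68W20.
\end{abstract}

\section{Introduction}

In the Sherrington--Kirkpatrick (SK) model, $N$ spins take values in $\{-1,1\}$, and every pair of spins interacts through an independent Gaussian coupling. The Gibbs measure depends on an inverse temperature $\beta>0$ and an external field $h$. At low temperature the model is in its \emph{spin glass phase}, where replica symmetry is broken. For $h=0$, this is the region $\beta>1$.

Ho and Maillard \cite{HM22} considered the sampling problem for the branching random walk. Their algorithm descends a renormalized tree and chooses each block of generations according to a locally computable law. Decomposing the Kullback--Leibler divergence along the tree, they showed that below the critical inverse temperature the output is within relative entropy $o(N)$ of the Gibbs measure. In the spin glass phase of the SK model, near-optimal configurations can be found efficiently \cite{Mon19}, whereas sampling is regarded as hard \cite{EMS22,LSS26}. As far as we know, it was open at every point of this phase whether a polynomial-time algorithm can reach relative entropy $o(N)$.

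We answer this question positively for all $\beta$ and $h$, with the bound $O(\sqrt N)$. The hypercube comes with no tree, so we make one: each spin receives an independent random clock, and the spins are drawn in blocks as their clocks ring. Along this tree, the decomposition of \cite{HM22} telescopes. It then remains to show that: a) the energy and the entropy of the output are those of a one-spin martingale, up to small errors; b) for a suitable law of the clocks, they add up to the Parisi free energy.

\subsection{Notations and main results}

Fix $\beta>0$ and $h\ge0$; negative fields are covered by symmetry. Throughout, $C$ and $c$ denote positive constants that depend only on $(\beta,h)$ and may change from line to line. We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_2$ for the $L^2$ norm of a random variable.

\paragraph{Gibbs measures.}
Let $A$ be an $N\times N$ GOE matrix: it is symmetric, and its entries on and above the diagonal are independent centered Gaussians, of variance $2/N$ on the diagonal and $1/N$ elsewhere. For $\sigma\in\{-1,1\}^N$, set
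\[
H_N(\sigma)=\frac\beta2\ip{\sigma}{A\sigma}+h\sum_{i=1}^N\sigma_i,\qquad
Z_N=\sum_\sigma e^{H_N(\sigma)},\qquad
\mu_N(\sigma)=\frac{e^{H_N(\sigma)}}{Z_N}.
\]
Given a probability measure $\zeta$ on $[0,1]$, let $\alpha(t)=\zeta([0,t])$ and let $\Phi$ solve
\begin{equation}\label{eq:pde}
\Phi_t+\frac{\beta^2}2\left(\Phi_{xx}+\alpha(t)\Phi_x^2\right)=0,\qquad \Phi(1,x)=\log(2\cosh x).
\end{equation}
The Parisi formula \cite{Gue03,Tal06} states that $N^{-1}\E\log Z_N$ converges to
\[
\Par=\min_\zeta\Big\{\Phi(0,h)-\frac{\beta^2}2\int_0^1t\alpha(t)\,dt\Big\}.
\]
The minimizer is unique \cite{AC15b} and is called the \emph{Parisi measure}. From now on, $\zeta$, $\alpha$ and $\Phi$ refer to it. For a standard Brownian motion $W$, define
\begin{gather*}
dX_t=\beta^2\alpha(t)\Phi_x(t,X_t)\,dt+\beta\,dW_t,\qquad X_0=h,\\
M_t=\Phi_x(t,X_t),\qquad \chi_t=\Phi_{xx}(t,X_t),\qquad \Gamma(t)=\E M_t^2 .
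\end{gather*}
We need the following standard results.

\begin{fact}\label{fact:parisi}\
\begin{enumerate}
\item \textup{\cite{Gue03}} For every $N$, we have $\E\log Z_N\le N\Par$.
\item \textup{\cite{AC15a,AC15b,JT16}} The function $\Phi(t,\cdot)$ is even. Its derivatives of order at least one are bounded and continuous in $(t,x)$, with $|\Phi_x|\le1$ and $0<\Phi_{xx}\le1$. It\^o's formula applies to $\Phi$ and to these derivatives. In particular,
\[
d\Phi(t,X_t)=\tfrac{\beta^2}2\alpha M_t^2\,dt+\beta M_t\,dW_t,\qquad dM_t=\beta\chi_t\,dW_t,
\]
and $d\chi_t=-\beta^2\alpha\chi_t^2\,dt+\beta\Phi_{xxx}(t,X_t)\,dW_t$. Thus $\Gamma'(t)=\beta^2\E\chi_t^2$.
\item \textup{\cite{AC15a,Che17,JT17}} Every $t$ in the support of $\zeta$ satisfies $\Gamma(t)=t$ and $\Gamma'(t)\le1$.
\end{enumerate}
\end{fact}

The next result is classical for $h=0$ and $\beta\le1$, where $\zeta=\delta_0$. The other cases were proved by Lopatto in two recent preprints: see \cite[Theorem~1.1]{Lop26a} for $h=0$ and \cite[Theorem~1.1]{Lop26b} for $h>0$.

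\begin{fact}\label{fact:support}
The support of $\zeta$ is an interval $[q_-,q]$, with $0\le q_-\le q<1$.
\end{fact}

Since $\alpha=1$ on $[q,1]$, we have
\begin{equation}\label{eq:explicit}
\Phi(t,x)=\log(2\cosh x)+\tfrac{\beta^2}2(1-t),\quad M_t=\tanh X_t,\quad \chi_t=1-M_t^2,\qquad t\in[q,1].
\end{equation}

\paragraph{Clocks.}
For $t\in[0,1]$, define
\[
S(t)=\begin{cases}1,&t\le q,\\[2pt] \dfrac{1-t}{1-\Gamma(t)},&t\ge q,\end{cases}
\qquad\qquad
Q(t)=\begin{cases}\Gamma(t),&t\le q,\\ t,&t\ge q.\end{cases}
\]
Both functions are continuous, because $\Gamma(q)=q$. The following proposition is proved in Section~\ref{sec:clocks}.

\begin{proposition}\label{prop:clocks}
We have $Q(t)\ge t$ for all $t\in[0,1]$, and $S$ is nonincreasing.
\end{proposition}

Hence there is a random variable $\tau\in(q,1)$ with $\PP(\tau>t)=S(t)$. We call it a \emph{clock}.

\paragraph{Algorithms.}
An algorithm receives $A$ and returns a point of $\{-1,1\}^N$. The \emph{law of the output} is the conditional law of this point given $A$. Arithmetic operations on reals, square roots, comparisons, integer parts, table look-ups, and uniform or Gaussian draws each cost one unit of time.

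Fix an integer $K$ with $2\le K\le N$. Let $s_0=0$, $s_1=1/K$, and
\begin{equation}\label{eq:grid}
s_{j+1}=Q(s_j)+1/K\qquad\text{for $j\ge1$, as long as $s_j<1$.}
\end{equation}
Let $n$ be the first index with $s_n\ge1$, and put $d_j=s_{j+1}-s_j$. Proposition~\ref{prop:clocks} gives
\begin{equation}\label{eq:gridbounds}
d_j\ge1/K,\qquad 2\le n\le K,\qquad \sum_{j=1}^{n-1}d_j=Q(s_{n-1})\le1 .
\end{equation}

The algorithm computes $M$ by an Euler scheme. Let $\mathbb T$ consist of $s_1,\dots,s_{n-1}$ and the multiples of $K^{-6}$ in $[0,1]$. Let $[x]$ be a point of $K^{-3}\mathbb Z\cap[-K,K]$ nearest to $x$. Given a path $W$, define recursively, for consecutive points $t<t'$ of $\mathbb T$,
\begin{equation}\label{eq:euler}
\hat X_t=h+\beta^2\int_0^t\alpha(r)\hat M_r\,dr+\beta W_t,\qquad
\hat M_s=\Phi_x(t,[\hat X_t])\quad\text{for }s\in[t,t').
\end{equation}
Algorithm~\ref{algo} builds one path $W^i$ for each spin, and $\hat M^i$ denotes the process \eqref{eq:euler} driven by $W^i$. All its random draws are independent.

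\begin{algorithm}[ht]
\caption{Recursive sampling with random clocks}\label{algo}
for each $i\le N$, draw a clock $\tau^i$, a uniform $U^i\in[-1,1]$ and a Brownian path $W^i$ on $[0,s_1]$\;
set $P_0=I$\;
\For{$j=1,\dots,n$}{
 \For{$i\in I_j:=\{i:s_{j-1}<\tau^i\le s_j\}$}{
  set $p_i=\hat M^i_{\tau^i}$; set $\sigma_i=1$ if $U^i\le p_i$, and $\sigma_i=-1$ otherwise\;}
 \If{$j<n$}{
  let $\by_j\in\R^N$ have $i$-th coordinate $\sigma_i$ if $\tau^i\le s_j$, and $\hat M^i_{s_j}$ otherwise\;
  set $\bu_j=P_{j-1}\by_j/\|P_{j-1}\by_j\|$ and $P_j=P_{j-1}-\bu_j\bu_j^\top$\;
  draw $\xi_j\sim\mathcal N(0,I)$ and set $\bg_j=\sqrt N\,P_jA\bu_j+(I-P_j)\xi_j$\;
  extend each $W^i$ to $[s_j,s_{j+1}]$ by a Brownian bridge with total increment $\sqrt{d_j}\,\bg_{j,i}$\;}
}
output $\sigma$
\end{algorithm}

If $P_{j-1}\by_j=0$, we let $\bu_j$ be the first nonzero column of $P_{j-1}$, normalized. In all cases, $P_j$ is the projection onto the orthogonal complement of $\bu_1,\dots,\bu_j$, and $P_j\by_j=0$. We denote the law of the output by $\nu_{K,N}$.

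\begin{remark}\label{rem:time}
The paths are needed only on $\mathbb T$, and a clock matters only through the cell of $\mathbb T$ that contains it. So Algorithm~\ref{algo} multiplies $A$ by a vector fewer than $K$ times and runs in time $O(KN^2+K^6N)$. It uses a table of constants: the $s_j$, and values of $S$, $\int\alpha$ and $\Phi_x$ on the above grids. The table has size polynomial in $K$ and depends only on $(\beta,h,K)$. As in the literature on optimization \cite{Mon19,EMS21,HCKO26}, we do not count the cost of solving the Parisi problem, that is, of preparing the table.
\end{remark}

\paragraph{Approximation.}
For probability measures on a finite set, write
\[
\Ent(\nu)=-\sum_\sigma\nu(\sigma)\log\nu(\sigma),\qquad
\kld\nu\mu=\sum_\sigma\nu(\sigma)\log\frac{\nu(\sigma)}{\mu(\sigma)}.
\]
Let $\eta(a)$ be the entropy of a $\pm1$ variable with mean $a$. We adopt the notion of approximation of \cite{HM22}.

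\begin{definition}\label{def:approx}
Random probability measures $(\nu_N)$ \emph{approximate} the Gibbs measure if $\kld{\nu_N}{\mu_N}/\Ent(\mu_N)$ tends to $0$ in probability.
\end{definition}

The denominator is of order $N$ at every temperature. This is well known, and we include a short proof in Section~\ref{sec:entropy}.

\begin{lemma}\label{lem:entropy}
There is $c>0$ such that $\PP(\Ent(\mu_N)\ge cN)\to1$ as $N\to\infty$.
\end{lemma}

\paragraph{Main results.}

\begin{theorem}[Approximation bound]\label{thm:main}
For every $\beta>0$ and $h\ge0$, there is a constant $C$ such that for all integers $2\le K\le N$,
\[
\E\,\kld{\nu_{K,N}}{\mu_N}\le C\Big(\frac NK+K\Big).
\]
\end{theorem}

\begin{corollary}[Absence of a hardness threshold]\label{cor:main}
Let $\beta>0$ and $h\ge0$.
\begin{enumerate}
\item For every $\varepsilon>0$, there is an algorithm with running time $O(N^2/\varepsilon)$ as $N\to\infty$ whose output law $\nu_N$ satisfies $\E\,\kld{\nu_N}{\mu_N}\le\varepsilon N$ for large $N$.
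\item There is an algorithm with running time $O(N^4)$ whose output law satisfies
\[
\E\,\kld{\nu_N}{\mu_N}\le C\sqrt N .
\]
In particular, it approximates the Gibbs measure in the sense of Definition~\ref{def:approx}.
\item Let $r_N/\sqrt N\to\infty$, and let $E_N\subset\{-1,1\}^N$ be sets, possibly depending on $A$, such that $\PP(\mu_N(E_N)\le e^{-r_N})\to1$. Then the algorithm of part 2 satisfies $\nu_N(E_N)\to0$ in probability.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} and Remark~\ref{rem:time}, with $K=2+\lceil2C/\varepsilon\rceil$ for part 1 and $K=\lceil\sqrt N\rceil$ for part 2. The last claim of part 2 follows from Markov's inequality and Lemma~\ref{lem:entropy}. Part 3 follows from the inequality $\nu(E)\log(1/\mu(E))\le\kld\nu\mu+\log2$.
\end{proof}

\subsection{Related work}

Addario-Berry and Maillard \cite{ABM20} asked for the threshold at which sampling becomes hard in the continuous random energy model. After the homogeneous case was treated in \cite{HM22}, Ho \cite{Ho23} found this threshold for relative entropy $o(N)$ and showed that it is infinite when the covariance function is concave. Corollary~\ref{cor:main} is the counterpart of that statement for the SK model. Lee and Wu \cite{LW24} obtained total variation guarantees at high temperature. These works rely on the independence of disjoint subtrees, which the SK model lacks.

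For the SK model at zero field, El Alaoui, Montanari and Sellke \cite{EMS22} and Celentano \cite{Cel24} gave a sampler in normalized Wasserstein distance for $\beta<1$. Recent preprints obtain total variation guarantees in the same range \cite{LSS26,DHMR26,HLY26}, as well as polynomial mixing of the Glauber dynamics for $\beta\le1$ \cite{OAI26}. Our theorem does not improve on these guarantees; its interest lies in the spin glass phase. For $\beta>1$, stable algorithms fail in Wasserstein distance \cite{EMS22}. Moreover, according to \cite{OAI26}, the mixing time of the Glauber dynamics from a typical equilibrium configuration lies between two stretched exponentials. There is no conflict with Theorem~\ref{thm:main}, since a relative entropy of order $\sqrt N$ still allows the weights of the pure states to be wrong. We know of no earlier polynomial-time algorithm with relative entropy $o(N)$ in this phase.

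Our algorithm owes much to work on optimization. Following Subag \cite{Sub21}, Montanari \cite{Mon19} introduced incremental message passing, in which each coordinate follows the martingale $M$. See also \cite{EMS21}, and Sellke \cite{Sel24} for the external field. The vectors $\bg_j$ come from Bolthausen's conditioning technique \cite{Bol14}, in the exact form given by Reeves \cite{Ree25}; Lemma~\ref{lem:gauss} below is not new. The closest algorithm to ours is that of Herman, Chakrabarti, Kim and Ozgul \cite{HCKO26}. They use Reeves's construction, with many Euler steps per matrix product, to come within $O(\sqrt N\log N)$ of the ground state energy at zero field under a full-support assumption. These results control the energy of the output. For sampling, one must also control its entropy given $A$. Rounding all the magnetizations at time $q$ is not enough, since it misses the Onsager term $\beta^2(1-q)^2/4$ of the free energy. The clocks recover exactly this term.

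Drawing spins successively from approximate marginals is known as decimation \cite{MRS07} or autoregressive sampling. It has been studied numerically for the SK model \cite{WWZ19}, and by methods of statistical physics for other mean-field models \cite{GDKZ24}. Proposition~\ref{prop:identity} is related to Mourrat's representation of the Parisi formula as a supremum over martingales \cite{Mou23}. Finally, the proof of Proposition~\ref{prop:clocks} uses two devices that appear in \cite{Lop26a,Lop26b}: the factorization of the law of $X_t$, and the comparison with a driftless Brownian motion. In the replica symmetric case, the behavior of $\Gamma$ on $[q,1]$ is closely tied to the de Almeida--Thouless problem \cite{JT17,Lop26c}.

\paragraph{Outline.}
Section~\ref{sec:decomp} decomposes the divergence along the tree. Section~\ref{sec:onespin} studies a single spin, proving Proposition~\ref{prop:clocks} and identifying the free energy. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Lemma~\ref{lem:entropy} in Section~\ref{sec:entropy}. Section~\ref{sec:open} lists open questions.

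\section{Decomposition of the Kullback--Leibler divergence}\label{sec:decomp}

This section reduces Theorem~\ref{thm:main} to a lower bound on an energy and on a sum of one-spin entropies. Let $\omega$ denote all the randomness of the algorithm except the $U^i$. It consists of the clocks, the initial paths, the centered bridges and the $\xi_j$. Let $\nu^\omega$ be the law of the output given $(A,\omega)$.

The blocks $I_1,\dots,I_n$ are determined by $\omega$ and partition $\{1,\dots,N\}$. They define a tree whose vertices at depth $j$ are the configurations on $I_1\cup\dots\cup I_j$. By induction on $j$, the paths $W^i$ on $[0,s_j]$ are functions of $A$, $\omega$ and the spins in $I_1\cup\dots\cup I_{j-1}$. The same is therefore true of $(p_i)_{i\in I_j}$. So, given $(A,\omega)$, the algorithm moves from a vertex $v$ of depth $j-1$ to a child drawn from the product measure $\nu^v$ with means $(p_i)_{i\in I_j}$. Let $\mu^v$ be the law of the spins in $I_j$ under $\mu_N$ conditioned on $v$, and let $v_0,\dots,v_n=\sigma$ be the vertices visited.

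\begin{proposition}\label{prop:decomp}
Writing $\E'$ for the expectation given $(A,\omega)$, we have
\[
\kld{\nu^\omega}{\mu_N}=\sum_{j=1}^n\E'\,\kld{\nu^{v_{j-1}}}{\mu^{v_{j-1}}}
=\log Z_N-\E'H_N(\sigma)-\sum_{i=1}^N\E'\eta(p_i).
\]
\end{proposition}

\begin{proof}
Both $\nu^\omega(\sigma)$ and $\mu_N(\sigma)$ are products of transition probabilities along the path from the root to $\sigma$. Taking the logarithm of their ratio and averaging gives the first equality, as in \cite[Section~2]{HM22}.

Let $Z(v)$ be the sum of $e^{H_N}$ over the leaves below $v$. The measure $\mu^v$ gives mass $Z(w)/Z(v)$ to a child $w$, and $\nu^v$ is a product measure. Hence the $j$-th term equals
\[
\E'\Big[\log Z(v_{j-1})-\log Z(v_j)-\sum_{i\in I_j}\eta(p_i)\Big].
\]
The sum over $j$ telescopes, with $Z(v_0)=Z_N$ and $Z(v_n)=e^{H_N(\sigma)}$.
\end{proof}

The law $\nu_{K,N}$ is the average of $\nu^\omega$ over $\omega$. By convexity of the divergence and part 1 of Fact~\ref{fact:parisi}, we obtain
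\begin{equation}\label{eq:reduction}
\E\,\kld{\nu_{K,N}}{\mu_N}\le\E\,\kld{\nu^\omega}{\mu_N}\le N\Par-\E H_N(\sigma)-\sum_{i=1}^N\E\,\eta(p_i).
\end{equation}
In particular, we never have to estimate the partition function of a proper subtree.

\section{The one-spin process}\label{sec:onespin}

In this section, $W$ is a Brownian motion, $\tau$ is a clock and $U$ is uniform on $[-1,1]$, the three being independent. We first show that clocks exist.

\subsection{Proof of Proposition~\ref{prop:clocks}}\label{sec:clocks}

We start with two lemmas for the case $\beta^2(1-q)>1$.

\begin{lemma}\label{lem:field}
If $\beta^2(1-q)>1$, then $q>0$ and $h\le\beta^2q$.
\end{lemma}

\begin{proof}
If $q=0$, then \eqref{eq:explicit} and $\Gamma(0)=0$ force $h=0$. Then $\beta^2=\Gamma'(0)\le1$, contrary to the assumption. So $v:=\beta^2q>0$.

Suppose that $h>v$. For $s\le q$, let $f(s,x)=\E\sech^2(x+\beta W_{q-s})$. This function is even and log-concave in $x$, hence nonincreasing in $|x|$. Since $\Phi_x(s,x)$ has the sign of $x$, It\^o's formula gives
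\[
\E f(q,X_q)-f(0,h)=\beta^2\int_0^q\alpha(s)\,\E[(\Phi_xf_x)(s,X_s)]\,ds\le0 .
\]
Therefore $1-q=1-\Gamma(q)=\E\sech^2X_q\le f(0,h)\le f(0,v)$.

Let $Y=v\epsilon+\sqrt v\,G$, where $\epsilon$ is a uniform sign and $G$ is an independent standard Gaussian. Then $\E[\epsilon\mid Y]=\tanh Y$, so
\[
f(0,v)=\E\sech^2Y=\E(\epsilon-\tanh Y)^2\le\E\Big(\epsilon-\frac Y{1+v}\Big)^2=\frac1{1+v}.
\]
Thus $(1-q)(1+\beta^2q)\le1$. As $q>0$, this means $\beta^2(1-q)\le1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:concave}
If $q>0$ and $h\le\beta^2q$, then $\Gamma$ is concave on $[q,1]$.
\end{lemma}

\begin{proof}
Fix $t\in(q,1)$ and let $\psi(x)=3\tanh^2x-1$. We have $\Gamma'=\beta^2\E(1-M^2)^2$ and $dM=\beta(1-M^2)\,dW$ on $[q,1]$, so It\^o's formula gives
\[
\Gamma''(t)=2\beta^4\,\E[\sech^4(X_t)\,\psi(X_t)].
\]
Let $B_s=h+\beta W_s$. By \eqref{eq:pde}, we have $d\Phi(s,B_s)=\Phi_x\,dB_s-\frac{\beta^2}2\alpha\Phi_x^2\,ds$. By Girsanov's theorem, the law of $X$ on $[0,t]$ therefore has density
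\[
\exp\Big(\int_0^t\alpha(s)\,d\Phi(s,B_s)\Big)=\exp\Big(\Phi(t,B_t)-\int\Phi(r,B_r)\,\zeta(dr)\Big)
\]
with respect to the law of $B$. The equality is an integration by parts, using $\zeta([0,t])=1$. In view of \eqref{eq:explicit}, $\Gamma''(t)$ is a positive multiple of
\[
\E[\sech^3(B_t)\,\psi(B_t)\,F],\qquad\text{where}\quad F=\exp\Big(-\int\Phi(r,B_r)\,\zeta(dr)\Big).
\]
Note that $F$ is a bounded nonincreasing functional of the path $|B|$, while $\psi(B_t)$ is increasing in $|B_t|$. We claim that
\begin{equation}\label{eq:fkg}
\E[\sech^3(B_t)\psi(B_t)F]\cdot\E[\sech^3B_t]\le\E[\sech^3(B_t)\psi(B_t)]\cdot\E[\sech^3(B_t)F].
\end{equation}
Indeed, the transition densities of $|B|$ are constant multiples of $e^{-(x^2+y^2)/2a}\cosh(xy/a)$ with $a>0$, and $\partial_x\partial_y\log\cosh(xy/a)\ge0$ for $x,y\ge0$. Let $0<r_1<\dots<r_k=t$. It follows that the law of $(|B_{r_1}|,\dots,|B_{r_k}|)$, reweighted by $\sech^3B_t$, has a log-supermodular density. Under such a law, any two bounded nondecreasing functions have nonnegative covariance, by the FKG inequality \cite{KR80}. This proves \eqref{eq:fkg} when the integral in $F$ is replaced by a Riemann--Stieltjes sum. The claim follows by bounded convergence.

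It remains to show that $\E[\sech^3(B_t)\psi(B_t)]\le0$. With $v=\beta^2t$, this expectation is a positive multiple of
\[
\int_0^\infty\sech^2(x)\,\psi(x)\,w(x)\,dx,\qquad\text{where}\quad w(x)=e^{-x^2/2v}\,\frac{\cosh(hx/v)}{\cosh x}.
\]
Since $h\le v$, the function $w$ is nonincreasing on $[0,\infty)$. If $x_0$ is the positive zero of $\psi$, then $\psi w\le w(x_0)\psi$ on $[0,\infty)$. Substituting $a=\tanh x$, we see that the integral is at most $w(x_0)\int_0^1(3a^2-1)\,da=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clocks}]
Facts~\ref{fact:parisi} and~\ref{fact:support} give $Q(t)=t$ on $[q_-,1]$. On $[0,q_-)$ we have $\alpha=0$, so $\chi$ is a martingale there and $\Gamma'(t)\le\Gamma'(q_-)\le1$. Hence $\Gamma(t)\ge\Gamma(q_-)-(q_--t)=t$ for $t\le q_-$. This proves the first statement.

The second statement amounts to
\begin{equation}\label{eq:mono}
(1-t)\Gamma'(t)\le1-\Gamma(t),\qquad t\in(q,1).
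\end{equation}
If $\beta^2(1-q)\le1$, the left-hand side is at most $\E\chi_t^2\le\E\chi_t=1-\Gamma(t)$. Otherwise, Lemmas~\ref{lem:field} and~\ref{lem:concave} give $\Gamma'(t)\le\Gamma'(q)\le1$, and hence $\Gamma(t)\le t$, on $[q,1]$. Then $(1-t)\Gamma'(t)\le1-t\le1-\Gamma(t)$.
\end{proof}

\subsection{The free energy of one spin}

Define
\[
\mathcal E=\beta\int_0^1S(t)\,\E\chi_t\,dt .
\]
We will see that this is the value of $\ip\sigma{A\sigma}/2N$ that the algorithm reaches.

\begin{proposition}\label{prop:identity}
We have $\beta\mathcal E+hM_0+\E\,\eta(M_\tau)=\Par$.
\end{proposition}

\begin{proof}
On $[0,q]$ we have $\alpha(t)\Gamma(t)=t\alpha(t)$, since $\alpha=0$ on $[0,q_-)$ and $\Gamma(t)=t$ on $[q_-,q]$. By It\^o's formula,
\begin{align*}
\E\,\Phi(q,X_q)&=\Phi(0,h)+\frac{\beta^2}2\int_0^qt\alpha(t)\,dt,\\
\E[X_qM_q]&=hM_0+\beta^2\int_0^qt\alpha(t)\,dt+\beta^2\int_0^q\E\chi_t\,dt .
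\end{align*}
Since $\eta(\tanh x)=\log(2\cosh x)-x\tanh x$, these identities and \eqref{eq:explicit} yield
\begin{equation}\label{eq:before}
\beta^2\int_0^q\E\chi_t\,dt+hM_0+\E\,\eta(M_q)=\Phi(0,h)-\frac{\beta^2}2\int_0^qt\alpha(t)\,dt-\frac{\beta^2}2(1-q).
\end{equation}
We have $\eta''(a)=-1/(1-a^2)$, so $d\eta(M_t)=-\beta X_t\chi_t\,dW_t-\frac{\beta^2}2\chi_t\,dt$ on $[q,1]$. On this interval, we also have $S(t)\E\chi_t=S(t)(1-\Gamma(t))=1-t$. As $\tau$ is independent of $W$, we get
\begin{equation}\label{eq:after}
\beta^2\int_q^1S(t)\E\chi_t\,dt+\E\,\eta(M_\tau)-\E\,\eta(M_q)=\frac{\beta^2}2\int_q^1(1-t)\,dt .
\end{equation}
The right-hand sides of \eqref{eq:before} and \eqref{eq:after} add up to $\Phi(0,h)-\frac{\beta^2}2\int_0^1t\alpha(t)\,dt=\Par$.
\end{proof}

\subsection{Some \texorpdfstring{$L^2$}{L2} bounds}

Define the \emph{ideal spin} $\sigma^*$ to be $1$ if $U\le M_\tau$ and $-1$ otherwise. Define $\sigma$ in the same way from $\hat M_\tau$. Let $\F_t$ be generated by $(W_s)_{s\le t}$, by the event $\{\tau\le t\}$, and by the value of $(\tau,U)$ on this event. Set
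\[
m_t=\begin{cases}M_t,&t<\tau,\\ \sigma^*,&t\ge\tau,\end{cases}
\qquad\qquad
y_t=\begin{cases}\hat M_t,&t<\tau,\\ \sigma,&t\ge\tau.\end{cases}
\]
Both processes are adapted. Since $M$ is a martingale independent of $(\tau,U)$, we have
\begin{equation}\label{eq:mart}
m_t=\E[\sigma^*\mid\F_t],\qquad \E m_t^2=1-S(t)(1-\Gamma(t))=Q(t),\qquad t\in[0,1].
\end{equation}

\begin{lemma}\label{lem:increments}
Let $0\le s<1$ and $t>s$. Then
\begin{equation}\label{eq:cov}
\E[\sigma^*(W_t-W_s)\mid\F_s]=\beta\,\mathbf 1_{\tau>s}\,\E\Big[\int_s^{t\wedge\tau}\chi_r\,dr\Bigm|\F_s\Big].
\end{equation}
If moreover $t\le1$, then
\begin{equation}\label{eq:var}
\E[(m_t-m_s)^2\mid\F_s]\le\beta^2(t-s)+\frac{S(s)-S(t)}{S(s)}.
\end{equation}
\end{lemma}

\begin{proof}
Both left-hand sides vanish on $\{\tau\le s\}$, so we work on $\{\tau>s\}$. Averaging over $U$ replaces $\sigma^*$ by $M_\tau=M_s+\beta\int_s^\tau\chi_r\,dW_r$. It\^o's isometry, applied conditionally on $\tau$, gives \eqref{eq:cov}. Next, let $p=(S(s)-S(t))/S(s)$, which is the conditional probability of $\{\tau\le t\}$. Then
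\[
\E[m_t^2\mid\F_s]=p+(1-p)\E[M_t^2\mid\F_s]\le p+m_s^2+\beta^2(t-s).
\]
This gives \eqref{eq:var}, because $m$ is a martingale.
\end{proof}

\begin{lemma}\label{lem:euler}
For all $t\in[0,1]$, we have
\[
\|\sigma-\sigma^*\|_2+\|y_t-m_t\|_2+\E|\eta(\hat M_\tau)-\eta(M_\tau)|\le CK^{-3/2}.
\]
\end{lemma}

\begin{proof}
Let $t<t'$ be consecutive points of $\mathbb T$ and let $s\in[t,t')$. Since $\Phi_x(t,\cdot)$ is $1$-Lipschitz,
\[
|\hat M_s-M_s|\le|\hat X_t-X_t|+K^{-3}+(|X_t|-K)_++|M_t-M_s|.
\]
The first term is at most $\beta^2\int_0^s|\hat M_r-M_r|\,dr$. The third is at most $X_t^4K^{-3}$, and $X_t$ has bounded moments. The fourth has $L^2$ norm at most $\beta K^{-3}$. Gr\"onwall's lemma gives $\|\hat M_s-M_s\|_2\le CK^{-3}$ for all $s<1$. By independence, the same bound holds at time $\tau$.

The first two estimates follow, since $\E(\sigma-\sigma^*)^2=2\E|\hat M_\tau-M_\tau|$. For the third, note that $\eta'=-\operatorname{artanh}$ is square integrable on $[-1,1]$, so $|\eta(a)-\eta(b)|\le C|a-b|^{1/2}$.
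\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first show that, on average over $A$, the coordinates of the algorithm are exactly independent copies of the one-spin process. We then estimate the energy.

\subsection{The law of the paths}

For $1\le j\le n$, let $\G_j$ be generated by the clocks, the $U^i$, the initial paths, the centered bridges, and $\bg_1,\dots,\bg_{j-1}$. For $j<n$, the vectors $\bu_1,\dots,\bu_j$ are $\G_j$-measurable, and $\xi_j$ is independent of $(A,\G_j)$.

\begin{lemma}[cf.\ \cite{Bol14,Ree25}]\label{lem:gauss}
For $j<n$, the vector $\bg_j$ is standard Gaussian and independent of $\G_j$. Moreover,
\[
\E[A\mid\G_n]=L_n,\qquad\text{where}\quad L_j=\frac1{\sqrt N}\sum_{k<j}\big(\bu_k(P_k\bg_k)^\top+(P_k\bg_k)\bu_k^\top\big).
\]
\end{lemma}

\begin{proof}
We show by induction that, given $\G_j$, the matrix $A$ has the law of
\begin{equation}\label{eq:condlaw}
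L_j+\sum_{k<j}\gamma_k\bu_k\bu_k^\top+P_{j-1}A'P_{j-1},
\end{equation}
where $A'$ is a GOE matrix and the $\gamma_k$ are $\mathcal N(0,2/N)$, all independent of each other and of $\G_j$. For $j=1$ there is nothing to prove.

Assume the statement for some $j<n$. The first two terms of \eqref{eq:condlaw} map $\bu_j$ into the span of $\bu_1,\dots,\bu_{j-1}$. In this representation, we thus have $P_jA\bu_j=\bz$, where $\bz=P_jA'\bu_j$. With $\gamma_j=\ip{\bu_j}{A'\bu_j}$, write
\[
P_{j-1}A'P_{j-1}=\gamma_j\bu_j\bu_j^\top+\bu_j\bz^\top+\bz\bu_j^\top+P_jA'P_j .
\]
By orthogonal invariance, $\gamma_j$, $\bz$ and $P_jA'P_j$ are conditionally independent, with $\gamma_j\sim\mathcal N(0,2/N)$ and $\bz\sim\mathcal N(0,P_j/N)$. So, given $\G_j$, the vector $\bg_j=\sqrt N\bz+(I-P_j)\xi_j$ is standard Gaussian and independent of $(\gamma_j,P_jA'P_j)$. Since $\bz=P_j\bg_j/\sqrt N$, the statement holds for $j+1$. Taking the mean of \eqref{eq:condlaw} for $j=n$ finishes the proof.
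\end{proof}

Consequently, the $W^i$ are Brownian motions on $[0,s_n]$, and the triples $(W^i,\tau^i,U^i)$ are independent copies of the triple of Section~\ref{sec:onespin}. Let $\sigma_i^*$, $m^i$ and $y^i$ be the objects attached to the $i$-th copy. From now on, $\sigma^*=(\sigma_i^*)_{i\le N}$ is a vector, and $\F_t$ is generated by the corresponding $\sigma$-fields of all $N$ copies. Note that $\by_j=(y^i_{s_j})_{i\le N}$, so $\bu_j$ and $P_j$ are $\F_{s_j}$-measurable. As $\sigma^*$ is $\G_n$-measurable, Lemma~\ref{lem:gauss} gives
\begin{equation}\label{eq:energy}
\frac12\E\ip{\sigma^*}{A\sigma^*}=\sum_{j=1}^{n-1}T_j,\qquad
T_j=\frac1{\sqrt N}\,\E\big[\ip{\sigma^*}{\bu_j}\ip{\sigma^*}{P_j\bg_j}\big].
\end{equation}

\subsection{The energy}

For $1\le j<n$, let $\bmm_j=(m^i_{s_j})_{i\le N}$ and $\Delta_j=\bmm_j-\bmm_{j-1}$, with the convention $\bmm_0=\by_0=0$. By \eqref{eq:grid}, we have $d_1=Q(s_1)$ and $d_j=Q(s_j)-Q(s_{j-1})$ for $j\ge2$. So \eqref{eq:mart} shows that the coordinates of $\Delta_j$ are iid with second moment $d_j$. This is the reason for the choice of the grid. The next lemma shows that orthogonalization removes little of these vectors. Set
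\[
R_j=\frac{\|P_{j-1}\Delta_j\|}{\sqrt{Nd_j}}.
\]

\begin{lemma}\label{lem:R}
There are numbers $\theta_j\ge0$ such that
\[
\E(1-R_j)^2\le2\theta_j,\qquad 0\le1-\E R_j\le2\theta_j,\qquad \sum_{j=1}^{n-1}Nd_jS(s_j)\theta_j\le(5+\beta^2)K .
\]
\end{lemma}

\begin{proof}
Write $R_j^2=V-D$, where $V=\|\Delta_j\|^2/(Nd_j)$ and $D=\|(I-P_{j-1})\Delta_j\|^2/(Nd_j)$. Then $\E V=1$, and in particular $\E R_j\le1$. Put $\theta_j=\Var V+\E D$. The first two bounds follow from
\[
(1-R_j)^2\le2(1-\sqrt V)^2+2(\sqrt V-R_j)^2\le2(1-V)^2+2D
\]
and from the identity $2(1-R_j)=(1-R_j^2)+(1-R_j)^2$.

The coordinates of $\Delta_j$ are bounded by $2$. Their fourth moment is thus at most $4d_j$, so $Nd_j\Var V\le4$. For $j=1$ we have $D=0$. For $j\ge2$, the coordinates of $\Delta_j$ are independent and centered given $\F_{s_{j-1}}$, while $I-P_{j-1}$ is an $\F_{s_{j-1}}$-measurable projection of rank less than $K$. By \eqref{eq:var},
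\[
Nd_j\,\E D\le K\Big(\beta^2(s_j-s_{j-1})+\frac{S(s_{j-1})-S(s_j)}{S(s_{j-1})}\Big).
\]
Since $S(s_j)\le S(s_{j-1})\le1$, we conclude that
\[
Nd_jS(s_j)\theta_j\le4+K\beta^2(s_j-s_{j-1})+K\big(S(s_{j-1})-S(s_j)\big).
\]
Summing over $j<n$ gives the last bound.
\end{proof}

\begin{proposition}\label{prop:energy}
We have $\frac12\E\ip{\sigma^*}{A\sigma^*}\ge N\mathcal E-C(N/K+K)$.
\end{proposition}

\begin{proof}
Fix $j<n$, and drop the index $j$ from $\bu_j$, $\bg_j$, $\bmm_j$, $P_j$ and $R_j$. Define
\[
\kappa_i=\frac{\E[\sigma_i^*\bg_i\mid\F_{s_j}]}{\sqrt{d_j}},\qquad \bar\kappa=\frac1N\sum_{i=1}^N\kappa_i,\qquad k_j=\E\kappa_1 .
\]
The $\kappa_i$ are iid. Since $\sqrt{d_j}\,\bg_i=W^i_{s_{j+1}}-W^i_{s_j}$, equation \eqref{eq:cov} shows that $0\le\kappa_i\le\beta\mathbf 1_{\tau^i>s_j}$, and that
\begin{equation}\label{eq:kappa}
k_j\le\beta S(s_j),\qquad \Var\bar\kappa\le\frac{\beta^2S(s_j)}N,\qquad
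d_jk_j=\beta\int_{s_j}^{s_{j+1}\wedge1}S(t)\,\E\chi_t\,dt .
\end{equation}

We first compute the conditional expectation in $T_j$. Let $\epsilon=\sigma^*-\bmm$. Given $\F_{s_j}$, the pairs $(\epsilon_i,\bg_i)$ are independent and centered. So $\epsilon_i\bg_l$ and $\epsilon_i\epsilon_{i'}\bg_l$ have conditional mean zero unless all their indices coincide. Moreover, $\epsilon_i^2=1-2\bmm_i\sigma_i^*+\bmm_i^2$, so $\epsilon_i^2\bg_i$ has conditional mean $-2\sqrt{d_j}\,\bmm_i\kappa_i$. Expanding the product, we find
\[
\frac{\E[\ip{\sigma^*}{\bu}\ip{\sigma^*}{P\bg}\mid\F_{s_j}]}{\sqrt{d_j}}
=\ip\bmm\bu\sum_iP_{ii}\kappa_i+\sum_i\bu_i\kappa_i(P\bmm)_i-2\sum_i\bu_i\kappa_iP_{ii}\bmm_i .
\]
By the Cauchy--Schwarz inequality, the last two terms together are at most $3\beta\sqrt N$ in absolute value. Hence
\begin{equation}\label{eq:T1}
T_j\ge N\sqrt{d_j}\,\E[ab]-3\beta\sqrt{d_j},\qquad\text{where}\quad a=\frac{\ip\bmm\bu}{\sqrt N},\quad b=\frac1N\sum_iP_{ii}\kappa_i .
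\end{equation}

Next, we replace $a$ by $\sqrt{d_j}R$ and $b$ by $\bar\kappa$. By construction,
\[
\ip{\by_j}{\bu}=\|P_{j-1}\by_j\|=\|P_{j-1}(\by_j-\by_{j-1})\|.
\]
Together with Lemma~\ref{lem:euler}, this gives
\[
\E|a-\sqrt{d_j}R|\le\frac{2\,\E\|\by_j-\bmm_j\|+\E\|\by_{j-1}-\bmm_{j-1}\|}{\sqrt N}\le CK^{-3/2}.
\]
We also have $0\le b\le\beta$ and $b\ge\bar\kappa-\beta K/N$, because $I-P$ is a projection of rank less than $K$. Using $R\ge0$ and $\E R\le1$, we deduce from \eqref{eq:T1} that
\begin{equation}\label{eq:T2}
T_j\ge Nd_j\,\E[R\bar\kappa]-\beta Kd_j-C\sqrt{d_j}\,(1+NK^{-3/2}).
\end{equation}

Finally, Lemma~\ref{lem:R}, \eqref{eq:kappa} and the Cauchy--Schwarz inequality give
\begin{align*}
\E[R\bar\kappa]&=k_j-k_j(1-\E R)+\E[(R-1)(\bar\kappa-k_j)]\\
&\ge k_j-2\beta S(s_j)\theta_j-\beta\sqrt{2S(s_j)\theta_j/N}\\
&\ge k_j-3\beta S(s_j)\theta_j-\beta/N .
\end{align*}
We insert this in \eqref{eq:T2} and sum over $j$. By \eqref{eq:gridbounds}, we have $\sum d_j\le1$ and $\sum\sqrt{d_j}\le\sqrt K$. The last bound of Lemma~\ref{lem:R} then yields
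\[
\sum_{j=1}^{n-1}T_j\ge N\sum_{j=1}^{n-1}d_jk_j-C\Big(\frac NK+K\Big).
\]
By \eqref{eq:kappa}, we have $\sum d_jk_j=\beta\int_{1/K}^1S(t)\E\chi_t\,dt\ge\mathcal E-\beta/K$. The proposition now follows from \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $|H_N(\sigma)-H_N(\sigma^*)|\le(\beta\|A\|+h)\sqrt N\,\|\sigma-\sigma^*\|$ and $\E\|A\|^2\le C$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:euler},
\[
\E H_N(\sigma)\ge\E H_N(\sigma^*)-CNK^{-3/2}.
\]
Each $p_i$ has the law of $\hat M_\tau$, so the same lemma gives $\E\,\eta(p_i)\ge\E\,\eta(M_\tau)-CK^{-3/2}$. Since $\E\sigma_i^*=M_0$, Proposition~\ref{prop:energy} implies
\[
\E H_N(\sigma)+\sum_{i=1}^N\E\,\eta(p_i)\ge N\big(\beta\mathcal E+hM_0+\E\,\eta(M_\tau)\big)-C\Big(\frac NK+K\Big).
\]
By Proposition~\ref{prop:identity}, the first term on the right equals $N\Par$. We conclude with \eqref{eq:reduction}.
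\end{proof}

\begin{remark}
The proof gives the same bound for $\nu^\omega$. For this measure, the probability $\nu^\omega(\sigma)=\prod_i(1+\sigma_ip_i)/2$ of any configuration can be computed exactly, by one run of the algorithm with the spins prescribed. So an explicit autoregressive model, of the kind sought numerically in \cite{WWZ19}, has variational free energy within $O(\sqrt N)$ of $\log Z_N$ in expectation.
\end{remark}

\section{Proof of Lemma~\ref{lem:entropy}}\label{sec:entropy}

Let $A^\circ$ be $A$ with its diagonal set to zero, so that $\|A^\circ\|\le2\|A\|$. Under $\mu_N$, the mean of $\sigma_i$ given all the other spins is $\tanh\ell_i(\sigma)$, where $\ell_i(\sigma)=\beta(A^\circ\sigma)_i+h$. By the chain rule, and since conditioning reduces entropy,
\[
\Ent(\mu_N)\ge\sum_\sigma\mu_N(\sigma)\sum_{i=1}^N\eta(\tanh\ell_i(\sigma)).
\]
With probability tending to one, $\|A\|\le3$. On this event, $\|\ell(\sigma)\|\le(6\beta+h)\sqrt N$ for every $\sigma$, so at least $N/2$ indices satisfy $|\ell_i(\sigma)|\le12\beta+2h$. The lemma follows with $c=\frac12\eta(\tanh(12\beta+2h))$. \qed

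\section{Open questions and further directions}\label{sec:open}

\begin{enumerate}
\item What is the infimum of the exponents $a$ for which relative entropy $N^a$ can be reached in polynomial time in the spin glass phase? Corollary~\ref{cor:main} shows that it is at most $1/2$. The hardness result of \cite{EMS22} suggests that it may be positive, but we prove no lower bound.

\item The clocks and the inequality \eqref{eq:mono} have natural analogues for mixed $p$-spin models. There, we do not expect the inequality to follow from connectedness of the support. It would be interesting to find the smallest specific relative entropy that efficient algorithms can reach in these models, and to know whether clocks that depend on the magnetization attain it.
\end{enumerate}

\end{document}
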